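# Asymptotic Cones Characterize Uniform Lattices of Higher Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to a theorem of Kleiner and Leeb. If the asymptotic cones of a finitely generated group are uniformly bi-Lipschitz to thick irreducible Euclidean buildings of dimension at least three, then the group acts properly and cocompactly on a symmetric space or a Bruhat–Tits building. The same holds in dimension two under a Moufang condition. The proof constructs a sublinearly Morse boundary for the abstract group and shows that it is a compact spherical building.

## 1. Introduction

Asymptotic cones recognize two classical families of finitely generated groups. A group is virtually nilpotent exactly when all its cones are locally compact, and it is hyperbolic exactly when all its cones are $\mathbb R$-trees [Gr1, Gr2, D]. For uniform lattices of higher rank, Kleiner–Leeb [KL] proved that the cones are Euclidean buildings. We address the converse: must a group whose cones are higher rank buildings be such a lattice?

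Throughout, $W$ is an irreducible finite reflection group of rank $r\ge2$, acting on a Euclidean space $\mathfrak a$. A *$W$-building* is a thick Euclidean building in the sense of [KL] with affine Weyl group $W\ltimes\mathfrak a$. A *model space of type $W$* is a symmetric space of non-compact type, or a thick locally finite Bruhat–Tits building, with spherical Weyl group $W$.

**Definition 1.1.** A finitely generated group $\Gamma$ is *asymptotically of type $W$* if there is $L\ge 1$ such that every asymptotic cone of $\Gamma$ is $L$-bi-Lipschitz to some $W$-building.

The building may vary with the cone, and no compatibility between different cones is required.

**Theorem** (Theorem 5.1). *Let $r\ge3$. A finitely generated group is asymptotically of type $W$ if and only if it acts properly and cocompactly by isometries on a model space of type $W$. For $r=2$, such an action exists provided the group is asymptotically of type $W$ and the links of some cone are Moufang.*

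**Corollary** (Theorem 6.1). *Let $n\ge3$ and $X=\mathrm{SL}(n,\mathbb R)/\mathrm{SO}(n)$. If the cones of $\Gamma$ are uniformly bi-Lipschitz to cones of $X$, then $\Gamma$ is, modulo a finite normal subgroup, a uniform lattice in $\mathrm{Isom}(X)$.*

The closest earlier theorems start from a map between the group and a given model space. Kleiner–Leeb [KL] and Eskin–Farb [EF] assume a quasi-isometry. Grayevsky [G] assumes a sublinear bi-Lipschitz equivalence, in the sense of Cornulier [C], with a lattice. For uniform lattices, both kinds of map give the hypothesis of Definition 1.1. Leeb [L] characterizes model spaces by their Tits boundaries, but within the class of CAT(0) spaces. The cones of given symmetric spaces are compared in [KSTT, KT]. Here there is no map, no model space and no curvature condition to start from. To our knowledge the converse was not known in this form, even for $\mathrm{SL}(n,\mathbb R)$.

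Our starting point is Wen's sublinearly Morse boundary [W]. Wen considers sequences in a symmetric space whose Cartan projections are regular up to sublinear errors, and shows that they converge in a flag manifold. Adapting an argument of Kapovich–Leeb–Porti [KLP], Wen then passes to an asymptotic cone, where the errors vanish and the geometry of the building controls the sequence.

We use this idea in the opposite direction. Since only the cones matter, such sequences can be defined in any group that is asymptotically of type $W$. Their boundary then supplies the missing flag manifolds.

**Theorem** (Theorem 4.1 and Proposition 5.2). *Let $\Gamma$ be asymptotically of type $W$, with $r\ge2$. Its sublinearly Morse boundary is a compact thick spherical building of type $W$, and $\Gamma$ acts properly and cocompactly on the space of frames of this building.*

Frames, defined in Section 2.3, play the role of triples in the boundary of a hyperbolic group [B]. The last step applies the classification of compact buildings, as Burns–Spatzier did for rank rigidity [BS].

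The uniformity of $L$ is used in Section 3, and we do not know whether homeomorphisms of cones would suffice. For $r=2$ without the Moufang condition we prove only the boundary theorem. Lattices on exotic $\tilde A_2$-buildings show that a larger class of model spaces would be needed there.

## 2. Settings and Preliminaries

### 2.1. Euclidean buildings

Let $\mathfrak a^+$ be a closed Weyl chamber and let $\varpi_1,\dots,\varpi_r$ be the unit vectors on its edges. Let $D$ be the finite group of linear isometries preserving $\mathfrak a^+$. Let $\Theta$ be the finite set of angles between vectors of $\bigcup_i W\varpi_i$. Fix $b_0,b_1\in(0,\pi)$, with $b_0$ below every nonzero element of $\Theta$ and $b_1$ above every element other than $\pi$.

A $W$-building $Y$ has a vector distance $\kappa:Y\times Y\to\mathfrak a^+$ and a CAT(0) metric $\rho=\|\kappa\|$. A segment $[x,y]$ has *type $i$* if $\kappa(x,y)\in\mathbb R_{>0}\varpi_i$. A segment or ray of some type $i$ is said to have *vertex type*. Every segment $[p,x]$ lies in a Weyl chamber with tip $p$.

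The links $\Sigma_pY$ and the Tits boundary $\partial_TY$ are thick spherical buildings of type $W$. In such a building, the angle between two vertices lies in $\Theta$. Vertices of types $i\ne j$ make an angle of at least $\angle(\varpi_i,\varpi_j)$, with equality exactly when they are incident. Any two chambers have a common opposite chamber. See [KL, AB] for these facts.

Write $\tilde\angle_p(x,y)$ for the comparison angle. It is nondecreasing as $x$ and $y$ move outward along rays from $p$. Its limit at $p$ is the angle in $\Sigma_pY$, and its limit at infinity is the Tits angle [BH].

**Fact 2.1** ([KL, Sections 5 and 6.4]).

1. A pointed ultralimit of $W$-buildings is a $W$-building, with the limiting vector distance.
2. Every asymptotic cone of a model space of type $W$ is a $W$-building.
3. Every homeomorphism between $W$-buildings is a homothety. In particular, it changes $\kappa$ only by a positive scalar and an element of $D$.

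The proof of (1) does not depend on the index set of the ultrafilter, and we allow arbitrary index sets in Section 3.

**Lemma 2.2.** *Consider two rays of vertex type from $p$. Let $x$ lie strictly between $p$ and $x'$ on the first, and $y$ strictly between $p$ and $y'$ on the second. If $\tilde\angle_p(x,y)=\tilde\angle_p(x',y')$, then this angle belongs to $\Theta$.*

*Proof.* Parametrize $[p,x']$ and $[p,y']$ affinely by $c,c':[0,1]\to Y$. By monotonicity, $\tilde\angle_p(c(t),c'(t))$ is constant for $t$ near $1$. So the convex function $\rho(c(t),c'(t))$ meets its chord at an interior point, and is therefore linear. The common angle is then the angle between two vertices of $\Sigma_pY$. ∎

### 2.2. Asymptotic cones

From now on $\Gamma$ is asymptotically of type $W$. Let $d$ be a word metric and put $|g|=d(e,g)$. We also write $d$ and $e$ for the metric and base point of a cone. We may assume all cones are based at $e$.

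By Fact 2.1(3), the vector distance on a cone is unique up to scale and $D$. Every $d$-isometry of the cone is a $\rho$-homothety. Its ratio is $1$, since the bi-Lipschitz bounds apply to all its powers. We call $\kappa$ *normalized* if
$$\sup\{\rho(e,y):d(e,y)\le1\}=1.$$
By homogeneity this does not depend on the base point. After replacing $L$ by $L^2$, every normalized metric satisfies $L^{-1}d\le\rho\le Ld$.

Put $M=10L^2$ and $R_k=M^k$. For integers $k_n\to\infty$ and a non-principal ultrafilter $\omega$, let
$$\mathcal X(k_n)=\omega\text{-}\lim\,(\Gamma,d/R_{k_n},e).$$
Every cone is a rescaling of one of these. Sequences $g=(g_n)$ with $|g_n|=O(R_{k_n})$ act transitively on $\mathcal X(k_n)$ by isometries. Below, "almost every $n$" refers to $\omega$.

### 2.3. Frames

**Definition 2.3.** A *frame* in a spherical building of type $W$ is a tuple of vertices $(v_i,v_i^-,u_i)_{1\le i\le r}$ such that:

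1. the sets $c=\{v_1,\dots,v_r\}$, $c^-=\{v_1^-,\dots,v_r^-\}$ and $c_i=(c\setminus\{v_i\})\cup\{u_i\}$ are chambers;
2. for every $i$,
$$\angle(v_i,u_i)\ge b_0,\qquad \angle(v_i,v_i^-)\ge b_1,\qquad \angle(u_i,v_i^-)\ge b_1.$$

The indexing need not agree with the types, so every automorphism preserves the set of frames. We call the inequalities in (2) the *frame inequalities*. They say that $c_i\ne c$ and that $c$ and $c_i$ are both opposite $c^-$. Every thick building has frames, because exactly one chamber on each panel of $c$ fails to be opposite $c^-$.

**Lemma 2.4.** *Let $Y$ be a $W$-building or a model space. Each frame of $\partial_TY$ has a center in $Y$, defined equivariantly under isometries, with the following properties.*

1. *If $Y$ is a $W$-building, the center is the unique point $p$ at which the frame inequalities hold in $\Sigma_pY$.*
2. *If $Y$ is a model space, $\mathrm{Isom}(Y)$ acts properly on the space of frames, with the cone topology.*

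*Proof.* Let $F$ be the flat joining $c$ and $c^-$. Let $c_i'$ be the chamber of $\partial F$ adjacent to $c$ across the panel $c\setminus\{v_i\}$. The parallel set of the corresponding wall splits as $\mathbb R^{r-1}\times T_i$, where $T_i$ is a tree or a rank one symmetric space. The ideal points of $T_i$ correspond to the chambers containing this panel.

We have $F=\mathbb R^{r-1}\times\ell_i$, where $\ell_i$ joins $c$ to $c_i'$. The chamber $c_i$ is a third ideal point, because $c_i'$ is not opposite $c^-$. Let $t_i$ be its projection to $\ell_i$. The hyperplanes $\mathbb R^{r-1}\times\{t_i\}$ of $F$ are parallel to the $r$ walls of a Weyl chamber. They meet in a single point, which we take as the center.

For (1), the germs of $c$ and $c^-$ at $p$ are opposite exactly when $p\in F$. For such $p$, the remaining inequalities say that the germs of $c,c_i',c_i$ are distinct for each $i$. This means that $p$ projects to the branch point $t_i$ in every $T_i$.

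For (2), the flat $F$ depends continuously on the opposite pair $(c,c^-)$. Each projection depends continuously on the three distinct ideal points. So the center is a continuous equivariant map to $Y$, on which $\mathrm{Isom}(Y)$ acts properly. ∎

### 2.4. Compact buildings

A spherical building is *compact* if its vertex sets $V_1,\dots,V_r$ are compact metrizable spaces and its chambers form a closed subset of $\prod_iV_i$.

**Fact 2.5.** A thick irreducible spherical building of rank at least three is Moufang [TW]. A thick subpolygon of a Moufang polygon is Moufang [VM, Section 5.2].

**Fact 2.6** ([BS, GKK, GKVW]). An infinite compact thick Moufang building of irreducible type $W$ and rank at least two is isomorphic, as a topological building, to the boundary of a model space of type $W$.

The connected case gives symmetric spaces, and the totally disconnected case gives locally finite buildings.

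**Fact 2.7** ([L, Theorem 1.3]). Every topological automorphism of the boundary of an irreducible model space of rank at least two is induced by a unique isometry.

## 3. A Cartan Projection on the Group

The building structure of a cone is not given as a limit of anything defined on $\Gamma$. We first show that it is one.

**Proposition 3.1.** *There are maps $\kappa_k:\Gamma\times\Gamma\to\mathfrak a^+$, for $k\ge0$, such that in every cone $\mathcal X(k_n)$:*

1. *$\kappa(x,y)=\omega\text{-}\lim\kappa_{k_n}(x_n,y_n)$ is a normalized vector distance;*
2. *for every $j\in\mathbb Z$, the limit of $\kappa_{k_n+j}$ is a positive multiple of $\kappa$.*

The argument is the usual proof of Beth's definability theorem. We use three results of continuous logic [BBHU]. The space of types in a countable language is compact and metrizable. Types pass to limits in ultraproducts, by Łoś's theorem. Two tuples of the same type are matched by an isomorphism of suitable ultrapowers, by the Keisler–Shelah theorem.

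*Proof.* Let $N_k$ be the bounded metric space $(\Gamma,\min(d/R_k,1))$. Let $\mathcal K$ be the smallest class that contains all $\prod_\omega N_{k_n}$ with $k_n\to\infty$ and is closed under ultraproducts. A *component* of a member of $\mathcal K$ is a maximal subset connected by finite chains with steps less than $1$. We give it the induced length metric.

The components of $\prod_\omega N_{k_n}$ are left translates of $\mathcal X(k_n)$. The components of an ultraproduct are pointed ultralimits of components. By Fact 2.1(1), every component is thus a homogeneous geodesic space that is $L$-bi-Lipschitz to a $W$-building. Normalization passes to ultralimits, because in a geodesic space the closed unit ball of the limit is the limit of the closed unit balls.

For a quadruple $z=(p,u,x,y)$ in one component, put
$$K(z)=D\cdot\big(\kappa(p,u),\kappa(x,y)\big)\in(\mathfrak a^+\times\mathfrak a^+)/D,$$
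with $\kappa$ normalized. By Fact 2.1(3), $K$ is well defined and invariant under isomorphisms. It commutes with ultraproducts of quadruples of bounded diameter. By the Keisler–Shelah theorem, $K(z)$ depends only on the type of $z$.

Let $T_m$ be the set of types realized in $\mathcal K$ by such quadruples of diameter at most $m$. If $t_l\in T_m$ and $t_l\to t$, an ultraproduct of realizations of the $t_l$ realizes $t$. Hence $T_m$ is compact and $K$ is continuous on it.

Given $z\in\Gamma^4$ and $k$, let $m\ge1$ be the least integer with $\operatorname{diam}z\le mR_k$. Choose $t\in T_m$ nearest to the type of $z$ in $N_k$, and put $K_k(z)=K(t)$.

Suppose that $z_n$ converges to a quadruple $z$ of $\mathcal X(k_n)$. Then $m$ is constant for almost every $n$. The types of the $z_n$ converge to the type of $z$, which lies in $T_m$. Therefore
$$\omega\text{-}\lim K_{k_n}(z_n)=K(z).$$

It remains to remove the ambiguity by $D$. Fix a unit vector $v\in\mathfrak a^+$ with trivial stabilizer in $D$. Choose $u_k$ with $|u_k|\le2LR_k$ that minimizes the distance from $K_k(e,u_k,e,e)$ to $D\cdot(v,0)$. This distance tends to zero, since every cone has a point $u$ with $\kappa(e,u)=v$ and $d(e,u)\le L$.

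Take a representative of $K_k(e,u_k,x,y)$ whose first entry is nearest to $v$, and let $\kappa_k'(x,y)$ be its second entry. Then $\kappa'_k$ satisfies (1). So does $\kappa_k=\delta_k\kappa_k'$, for any choice of $\delta_k\in D$.

Choose the $\delta_k$ recursively so that $\kappa_{k+1}(e,u_k)$ makes the smallest possible angle with $\kappa_k(e,u_k)$. In any cone, the limits of $\kappa_{k_n+1}$ and $\kappa_{k_n}$ differ by a positive scalar and an element of $D$. Evaluating at $(e,u_{k_n})$ shows that this element is trivial. This proves (2). ∎

Put $\theta_k(x)=\kappa_k(e,x)/\|\kappa_k(e,x)\|$. Define $a_k(x,y)\in[0,\pi]$ to be the angle at $e$ given by the law of cosines for the side lengths
$$\|\kappa_k(e,x)\|,\qquad \|\kappa_k(e,y)\|,\qquad \max\big(\|\kappa_k(x,y)\|,\|\kappa_k(y,x)\|\big).$$
We truncate the cosine to $[-1,1]$. Where a denominator vanishes we assign arbitrary values, keeping $a_k$ symmetric.

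For $x,y\ne e$ in $\mathcal X(k_n)$ and every $j\in\mathbb Z$, Proposition 3.1 gives
$$\omega\text{-}\lim\theta_{k_n+j}(x_n)=\frac{\kappa(e,x)}{\rho(e,x)},\qquad \omega\text{-}\lim a_{k_n+j}(x_n,y_n)=\tilde\angle_e(x,y).\tag{3.1}$$

## 4. The Sublinearly Morse Boundary

**Theorem 4.1.** *There is a compact thick spherical building $\partial_{SM}\Gamma$ of type $W$ on which $\Gamma$ acts by topological automorphisms. It is a sub-building of the link at $e$ in every asymptotic cone of $\Gamma$.*

### 4.1. Sublinearly Morse sequences

Let $S_k=\{x\in\Gamma:R_k\le|x|\le3R_k\}$. Let $\eta_k\ge0$ be the least number with the following property. For all $x\in S_k$, all $i$, and all $l\ge0$ with $|l-k|\le1$, there is $y\in S_l$ such that
$$\angle(\theta_l(y),\varpi_i)\le\eta_k,\qquad a_{\min(k,l)}(x,y)\le\angle(\theta_k(x),\varpi_i)+\eta_k.\tag{4.1}$$

We have $\eta_k\to0$. Otherwise, pass to a cone along counterexamples. The limit point $x$ lies in a Weyl chamber with tip $e$. On the edge of type $i$ of this chamber, choose $y$ with $d(e,y)=2M^{l-k}$. By (3.1), representatives of $y$ satisfy (4.1) with errors tending to zero, a contradiction.

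Put $\varepsilon_k=\sup_{l\ge k-1}\eta_l$, so that $\varepsilon_k\to0$.

**Definition 4.2.** A *sublinearly Morse sequence of type $i$* is an element $z\in\prod_{k\ge0}S_k$ such that, for all $k$,
$$\angle(\theta_k(z_k),\varpi_i)\le\varepsilon_k,\qquad a_k(z_k,z_{k+1})\le2\varepsilon_k.$$
Let $Z_i$ be the compact space of these sequences, and put $Z=\bigsqcup_iZ_i$.

Unlike the sequences in [W], these are sampled at geometric scales and point along an edge of the Weyl chamber. Applying (4.1) repeatedly, upward and downward, gives the following extension property:
$$\text{if } y\in S_k \text{ and }\angle(\theta_k(y),\varpi_i)\le\varepsilon_k,\text{ then } y=z_k\text{ for some }z\in Z_i.\tag{4.2}$$

For a sequence $z^n\in Z_i$ and $j\in\mathbb Z$, let $z(j)\in\mathcal X(k_n)$ be the limit of $z^n_{k_n+j}$.

**Lemma 4.3.**

1. *The points $z(j)$ lie, in increasing order, on a ray of type $i$ from $e$. We call it the limit ray of $(z^n)$ and denote its endpoint by $z(\infty)$.*
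2. *Every segment of vertex type issuing from $e$ is contained in a limit ray.*

*Proof.* By (3.1), $[e,z(j)]$ has type $i$ and $\tilde\angle_e(z(j),z(j+1))=0$. Moreover,
$$\rho(e,z(j))\le3LM^j<M^{j+1}/L\le\rho(e,z(j+1)).$$
Hence $z(j)$ lies in the interior of $[e,z(j+1)]$, which proves (1).

For (2), extend the given segment $[e,x]$ to a ray. Choose $j$ with $M^j>L^2d(e,x)$, and a point $x'$ on the ray with $d(e,x')=2M^j$. Apply (4.1) with $l=k=k_n+j$ to representatives of $x'$, and then apply (4.2). We obtain $z^n\in Z$ with $\tilde\angle_e(x',z(j))=0$. Both $x'$ and $z(j)$ are farther from $e$ than $x$ in the metric $\rho$. So the limit ray contains $x$. ∎

### 4.2. Angles at infinity

For $x,y\in Z$ and $g,h\in\Gamma$, write $a_k(gx,hy)=a_k(gx_k,hy_k)$. The errors $\varepsilon_k$ need not be summable. The next lemma shows that they nevertheless cannot accumulate.

**Lemma 4.4.** *For every $b\in(0,\pi)\setminus\Theta$ there is an integer $J=J(b)$ with the following property. If $x,y\in Z$, $k\ge J$ and $|g|,|h|\le R_{k-J}$, then*
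$$a_k(gx,hy)\ge b\quad\Longrightarrow\quad a_{k+1}(gx,hy)\ge b.$$

*Proof.* Suppose that $(x^n,y^n,g_n,h_n,k_n)$ is a counterexample for $J=n$. The isometries $g=(g_n)$ and $h=(h_n)$ of $\mathcal X(k_n)$ fix $e$. They carry the two limit rays to rays of vertex type from $e$. By (3.1),
$$\tilde\angle_e(gx(0),hy(0))\ge b\ge\tilde\angle_e(gx(1),hy(1)).$$
Monotonicity forces equality throughout. Lemma 2.2 then gives $b\in\Theta$, a contradiction. ∎

**Corollary 4.5.** *Let $x,y\in Z$ and $g,h\in\Gamma$.*

1. *The limit $\angle(gx,hy)=\lim_ka_k(gx,hy)$ exists and lies in $\Theta$. In every cone, it is the angle at $e$ between the corresponding rays.*
2. *For fixed $g,h$, this angle is lower semicontinuous on $Z\times Z$.*
3. *There is $z\in Z$ with $\angle(gy,z)=0$.*

*Proof.* By Lemma 4.4, the sequence $a_k(gx,hy)$ eventually stays on one side of each $b\notin\Theta$. So it converges. In a cone, all the angles $\tilde\angle_e(gx(j),hy(j))$ equal its limit. Letting $j\to-\infty$ proves (1).

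Suppose $\angle(gx,hy)>b$ with $b\notin\Theta$. Then $a_k(gx,hy)\ge b$ for some $k$ to which Lemma 4.4 applies. This condition involves only the $k$-th terms, so it holds on a neighborhood of $(x,y)$. On that neighborhood the limiting angle is at least $b$, which proves (2).

For (3), choose $z^m\in Z$ minimizing $a_m(gy,z^m)$. These minima tend to zero by Lemma 4.3(2), applied in a cone along any subsequence. By Lemma 4.4, there is $k_*$ such that
$$a_k(gy,z^m)<b_0\qquad\text{for } k_*\le k\le m \text{ and } m \text{ large}.$$
Any accumulation point $z$ of $(z^m)$ satisfies $\angle(gy,z)\le b_0$. Hence $\angle(gy,z)=0$. ∎

By (1), $\angle$ is a $\Gamma$-invariant pseudometric on the set of translates of sequences in $Z$. Define
$$V_i=Z_i/\{\angle=0\},\qquad V=\bigsqcup_i V_i,$$
with the quotient topology. By (2), the equivalence relation is closed. Thus $V$ is compact and metrizable, and $\angle$ is lower semicontinuous on $V\times V$.

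By (3), $\Gamma$ acts on $V$. Each element acts by a homeomorphism, since its graph is closed by (2).

**Lemma 4.6.** *Let $x^n,y^n\in Z$, and consider their limit rays in $\mathcal X(k_n)$.*

1. *Let $b\in(0,\pi)\setminus\Theta$ and fix $k\ge J(b)$. If $a_k(x^n,y^n)\ge b$ for almost every $n$, then the angle at $e$ between the limit rays is at least $b$.*
2. *If $g=(g_n)$ and $|g_n|=O(R_{k_n})$, then*
$$\angle_T\big(x(\infty),g\,y(\infty)\big)\le\omega\text{-}\lim\angle(x^n,g_ny^n).$$

*Proof.* In (1), Lemma 4.4 gives $\tilde\angle_e(x(j),y(j))\ge b$ for every $j$. Let $j\to-\infty$.

In (2), we may assume that the right side is less than $\pi$. Let $b\in(0,\pi)\setminus\Theta$ exceed it. For every large fixed $j$ and almost every $n$, we have $|g_n|\le R_{k_n+j-J(b)}$. Lemma 4.4 then forces $a_{k_n+j}(x^n,g_ny^n)<b$. Therefore $\tilde\angle_e(x(j),gy(j))\le b$ for all large $j$. These angles converge to the Tits angle as $j\to\infty$. ∎

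In particular, $x(\infty)$ depends only on the classes $[x^n]\in V$. Moreover, if $[x^n]=g_n[y^n]$ for all $n$, then $x(\infty)=g\,y(\infty)$.

### 4.3. Proof of Theorem 4.1

Fix a cone $\mathcal X(k_n)$ and let $\Sigma$ be its link at $e$. By Corollary 4.5(1), constant sequences embed $V$ in the vertex set of $\Sigma$, preserving types and angles. Let $B=\partial_{SM}\Gamma$ be the full subcomplex spanned by $V$.

Vertices in $V_i$ and $V_j$, with $i\ne j$, are incident exactly when their angle is at most $\angle(\varpi_i,\varpi_j)$. So $B$ does not depend on the cone. By lower semicontinuity, its chambers form a closed subset of $\prod_iV_i$. The group $\Gamma$ fixes $e$ in the cone and acts on $\Sigma$ by automorphisms preserving $B$. It remains to show that $B$ is a thick sub-building.

*Claim 1.* There is a type-preserving simplicial retraction $\mathrm{st}:\Sigma\to B$.

*Proof of claim.* Given a vertex $\sigma$ of $\Sigma$, use Lemma 4.3(2) to choose $x^n\in Z$ whose limit ray has direction $\sigma$. Let $x$ be the $\omega$-limit of $x^n$ in the compact space $Z$, and put $\mathrm{st}(\sigma)=[x]$.

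Let $\tau$ be another vertex, with corresponding choices $y^n$ and $y$. Suppose $0<b<\angle(x,y)$ and $b\notin\Theta$. Then $a_k(x,y)\ge b$ for some $k\ge J(b)$. For almost every $n$ we have $x^n_k=x_k$ and $y^n_k=y_k$. Lemma 4.6(1) gives $\angle(\sigma,\tau)\ge b$. Thus
$$\angle(\mathrm{st}\,\sigma,\mathrm{st}\,\tau)\le\angle(\sigma,\tau).$$
Taking $\sigma=\tau$ shows that $\mathrm{st}$ is well defined. It fixes $V$ and preserves types. By the displayed inequality, it also preserves incidence. ◇

It follows that $B$ is nonempty and that every simplex of $B$ lies in a chamber of $B$.

*Claim 2.* Every minimal gallery of $\Sigma$ between chambers of $B$ lies in $B$.

*Proof of claim.* Its image under $\mathrm{st}$ is a gallery with the same endpoints. By minimality, no two consecutive chambers of the image coincide. So the image has the same reduced type as the original gallery. A gallery of reduced type is determined by its type and endpoints. ◇

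*Claim 3.* Every panel of $B$ lies in at least three chambers of $B$.

*Proof of claim.* Let $P$ be a panel of cotype $i$. Let $c_1,c_2$ be chambers of $B$ containing $P$, possibly equal. Let $[x^1],[x^2]$ be their vertices of type $i$. We find a chamber of $B$ containing $P$ that differs from both.

Choose a vertex of $\Sigma$ opposite both $[x^1]$ and $[x^2]$. Realize it as the direction of the limit ray of a sequence $z^n\in Z$. By (3.1), for some $n$ with $k_n\ge J(b_1)$ we have
$$a_{k_n}(z^n,x^1)\ge b_1,\qquad a_{k_n}(z^n,x^2)\ge b_1.$$
By Lemma 4.4, the vertex $u=[z^n]$ of $B$ is opposite both $[x^1]$ and $[x^2]$.

Let $c'$ be a chamber of $B$ containing $u$. Let $c$ be the chamber of $\Sigma$ containing $P$ that is nearest to $c'$. It lies on a minimal gallery from $c_1$ to $c'$, so it belongs to $B$ by Claim 2.

Suppose that the type $i$ vertex of $c$ were opposite $u$. Then the Weyl distance from $c$ to $c'$ would be $w'w_0$, where $w_0$ is the longest element and $w'\in\langle s_j:j\ne i\rangle$. But
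$$\ell(s_iw'w_0)=\ell(w_0)-\ell(w')-1<\ell(w'w_0).$$
So another chamber containing $P$ would be nearer to $c'$, a contradiction. Hence $c\ne c_1,c_2$. ◇

Now restrict the Weyl distance $\delta$ of $\Sigma$ to the chambers of $B$. The only axiom of a building that is not automatically inherited is the following [AB, Section 5.1]: if $\delta(c,c')=w$ and $s$ is a generator, then some chamber $s$-adjacent to $c$ has distance $sw$ to $c'$.

If $\ell(sw)<\ell(w)$, this chamber is supplied by Claim 2. Otherwise any other chamber on the $s$-panel of $c$ works, and one exists by Claim 3. Claim 2 also identifies the simplices of $B$ with the residues of this chamber system. Thus $B$ is a thick sub-building of $\Sigma$. ∎

## 5. Main Theorem

**Theorem 5.1** (Main Theorem). *Let $\Gamma$ be asymptotically of type $W$. If $r=2$, assume also that the links of some asymptotic cone are Moufang. Then $\Gamma$ acts properly and cocompactly by isometries on a model space $X$ of type $W$, and $\partial_TX\cong\partial_{SM}\Gamma$.*

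*Conversely, every finitely generated group with such an action on a model space of type $W$ is asymptotically of type $W$.*

### 5.1. The action on frames

Let $\mathrm{Fr}\subset V^{3r}$ be the nonempty space of frames of $\partial_{SM}\Gamma$. The chamber conditions are closed. The frame inequalities are open, by lower semicontinuity and because $b_0,b_1\notin\Theta$. So $\mathrm{Fr}$ is locally compact. The next result needs no Moufang assumption.

**Proposition 5.2.** *The action of $\Gamma$ on $\mathrm{Fr}$ is proper and cocompact.*

*Proof.* Put $k_0=\max(J(b_0),J(b_1))$. For $k\ge k_0$, let $\mathrm{Fr}_k$ consist of the frames having representatives in $Z^{3r}$ that satisfy the frame inequalities with $a_k$ in place of $\angle$.

By Lemma 4.4, these inequalities persist at all larger scales and in the limit. They define open and closed subsets of $Z^{3r}$. Hence the sets $\mathrm{Fr}_k$ are compact and increasing, and every compact subset of $\mathrm{Fr}$ lies in one of them.

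Let $\mathfrak f_n$ be a sequence of frames. The endpoints of the corresponding limit rays form a tuple $\mathfrak f_\omega$ of vertices of $\partial_T\mathcal X(k_n)$. Lemma 4.6(2) has two consequences. First, $\mathfrak f_\omega$ satisfies the chamber conditions. Second,
$$(g_n^{-1}\mathfrak f_n)_\omega=g^{-1}\mathfrak f_\omega\qquad\text{whenever }|g_n|=O(R_{k_n}).\tag{5.1}$$

*Properness.* Suppose that $|g_n|\to\infty$, while $\mathfrak f_n$ and $g_n^{-1}\mathfrak f_n$ all lie in a fixed $\mathrm{Fr}_k$. Choose $k_n$ with $R_{k_n}\le|g_n|<R_{k_n+1}$. Then $ge\ne e$ in $\mathcal X(k_n)$.

By Lemma 4.6(1), both $\mathfrak f_\omega$ and $(g_n^{-1}\mathfrak f_n)_\omega$ satisfy the frame inequalities in the link at $e$. Both are therefore frames with center $e$. By (5.1) and the equivariance of the center, $ge=e$. This is a contradiction.

*Cocompactness.* Let $s(\mathfrak f)$ be the least $k\ge k_0$ with $\mathfrak f\in\mathrm{Fr}_k$. We claim that whenever $s(\mathfrak f)$ is large enough, some $g\in\Gamma$ satisfies $s(g^{-1}\mathfrak f)<s(\mathfrak f)$.

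Otherwise, choose frames $\mathfrak f_n$ that minimize $s$ in their orbits and have $k_n=s(\mathfrak f_n)\to\infty$. The frame inequalities for $a_{k_n}$ pass to comparison angles in $\mathcal X(k_n)$, and hence to Tits angles. So $\mathfrak f_\omega$ is a frame.

Write its center as $ge$, where $g=(g_n)$ and $|g_n|=O(R_{k_n})$. By (5.1), the frame $(g_n^{-1}\mathfrak f_n)_\omega$ has center $e$. It satisfies the frame inequalities in the link at $e$, and does so strictly since $b_0,b_1\notin\Theta$.

Comparison angles are at least as large as link angles. By (3.1) with $j=-1$, we get $g_n^{-1}\mathfrak f_n\in\mathrm{Fr}_{k_n-1}$ for almost every $n$. This contradicts minimality and proves the claim.

Iterating the claim shows that $\mathrm{Fr}=\Gamma\cdot\mathrm{Fr}_k$ for some $k$. ∎

### 5.2. Proof of Main Theorem

The group $\Gamma$ is infinite and acts properly on $\mathrm{Fr}\neq\emptyset$. Hence $\partial_{SM}\Gamma$ is infinite. It is Moufang by Theorem 4.1 and Fact 2.5.

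By Fact 2.6, it is the boundary of a model space $X$ of type $W$. By Fact 2.7, the boundary action comes from a homomorphism
$$\varphi:\Gamma\to\mathrm{Isom}(X).$$
Fix a frame $\mathfrak f$.

If $C\subset\mathrm{Isom}(X)$ is compact, then $C\mathfrak f$ is a compact subset of $\mathrm{Fr}$. By Proposition 5.2, only finitely many $g\in\Gamma$ satisfy $g\mathfrak f\in C\mathfrak f$. So $\varphi$ has finite kernel and discrete image.

Next, choose $k$ with $\mathrm{Fr}=\Gamma\cdot\mathrm{Fr}_k$. By Lemma 2.4(2), the set
$$C'=\{h\in\mathrm{Isom}(X):h\mathfrak f\in\mathrm{Fr}_k\}$$
is compact. We have $\mathrm{Isom}(X)=\varphi(\Gamma)C'$, so $\varphi(\Gamma)$ is a uniform lattice. Since $\mathrm{Isom}(X)$ acts properly and cocompactly on $X$, so does $\Gamma$.

For the converse, an orbit map is a quasi-isometry. It induces bi-Lipschitz maps of cones with a common constant, and Fact 2.1(2) applies. ∎

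## 6. Lattices in $\mathrm{SL}(n,\mathbb R)$

We end with a case in which the cones determine the model space explicitly.

**Theorem 6.1.** *Let $n\ge3$ and $X=\mathrm{SL}(n,\mathbb R)/\mathrm{SO}(n)$. Let $\Gamma$ be finitely generated. Suppose there is $L$ such that every asymptotic cone of $\Gamma$ is $L$-bi-Lipschitz to some asymptotic cone of $X$. Then there is a homomorphism $\Gamma\to\mathrm{Isom}(X)$ with finite kernel whose image is a uniform lattice.*

*Proof.* A cone of $X$ is the affine building of $\mathrm{SL}_n$ over Robinson's valued field [KSTT, KT]. Its links are flag complexes of $\mathbb P^{n-1}(F)$, where the residue field $F$ is real closed. In particular they are Moufang. Theorem 5.1 gives a proper cocompact action of $\Gamma$ on a model space $X'$ of type $A_{n-1}$.

By Theorem 4.1, $\partial_TX'$ is a thick sub-building of the flag complex of $\mathbb P^{n-1}(F)$. Choose projective coordinates using points of this sub-building. The incidence constructions of the field operations stay inside it. It is therefore the flag complex of $\mathbb P^{n-1}(F_0)$ for a subfield $F_0\subset F$.

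A model space with this boundary is the symmetric space or Bruhat–Tits building of $\mathrm{PGL}_n$ over a local field isomorphic to $F_0$. In every local field other than $\mathbb R$, the element $-1$ is a sum of squares. This is impossible in a subfield of a real closed field. Hence $F_0\cong\mathbb R$, and $X'$ is homothetic to $X$. ∎
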